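\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\inn}{^{\rm in}}
\newcommand{\out}{^{\rm out}}

\begin{document}
\title[Spherical Averages in Higher Step]{Spherical Averages on Nilpotent Groups of Higher Step}
\author{Claude}
\date{Autonomous unpublished manuscript}

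\begin{abstract}
We study the maximal operator $\mathcal M$ over Euclidean spheres in the horizontal plane of a stratified group $\G$. Its known $L^p$ bounds concern groups of step at most two. We prove, in arbitrary step, that $\mathcal M$ is bounded on $L^p(\G)$ for all $p>2$ if the horizontal plane has dimension at least six and no nonzero left invariant one-form vanishes on it. This covers the groups of unipotent triangular matrices and the maximal unipotent subgroups of split semisimple groups of rank at least six, whose step and derived length are unbounded. The proof combines a noncommutative averaging lemma, cone decoupling, and an algebraic analysis of the stationary frequencies.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\G$ be a stratified group of step $s$. That is, $\G$ is a simply connected nilpotent Lie group with Lie algebra $\g=V_1\oplus\cdots\oplus V_s$, where $[V_1,V_k]=V_{k+1}$ and $V_{s+1}=0$. Fix an inner product on $V_1$, put $d=\dim V_1$, and let $d\sigma$ be the normalized measure on the unit sphere $S^{d-1}\subset V_1$. For a Schwartz function $f$ on $\G$ set
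\begin{equation}\label{def}
\mathcal Af(x,t)=\int_{S^{d-1}}f(x\exp t\omega)\,d\sigma(\omega),\qquad
\mathcal Mf(x)=\sup_{t>0}|\mathcal Af(x,t)|.
\end{equation}
These spheres lie in translates of the horizontal plane $\exp V_1$, so their codimension can be arbitrarily large.

When $s=1$, this is the maximal operator of Stein \cite{St}. In 1997, Nevo and Thangavelu \cite{NeT} introduced it on the Heisenberg groups $\mathbb H^n$ in connection with pointwise ergodic theorems. In 2004, M\"uller and Seeger \cite{MS} and Narayanan and Thangavelu \cite{NaT} found the sharp range $p>d/(d-1)$ for $n\ge2$. Later Ryu and Seeger \cite{RS} proved the same range on every group of step two with $d\ge3$. The group $\mathbb H^1$ was treated for radial functions in \cite{BGHS}, and for all functions in the recent preprint \cite{H}. Kim \cite{K} and Ryu \cite{R} determined how the range changes, still in step two, when the sphere is lifted to certain quadrics or tilted planes.

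Much less is known in higher step. Govindan Sheri, Hickman and Wright \cite{GHW} bounded the lacunary version of \eqref{def} on all stratified groups. For the lacunary problem any power gain at high frequency suffices. For $\mathcal M$ the gain must exceed $1/p$ derivatives in $t$. In step two this comes from an explicit mixed Hessian which is linear in the central frequency, and no such description is available beyond step two. We have not found in the literature a bound for $\mathcal M$ on any $L^p$, $p<\infty$, for a group of step three or more. The purpose of this paper is to prove such bounds in arbitrary step.

\subsection{Results of Spherical Maximal Functions}

\begin{definition}
We call $\G$ \emph{horizontally nondegenerate} if no nonzero left invariant one-form pulls back to zero on $\exp V_1$. By \eqref{alpha} below, this means that
\begin{equation}\label{nd}
V_k=\operatorname{span}\{(\ad y)^{k-1}v:\ y,v\in V_1\}\qquad\text{for } 1\le k\le s.
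\end{equation}
\end{definition}

\begin{main}\label{main1}
Let $\G$ be a horizontally nondegenerate stratified group of any step, with $d\ge6$. Then
$$\|\mathcal Mf\|_{L^p(\G)}\le C_p\|f\|_{L^p(\G)}\qquad\text{for all } 2<p\le\infty .$$
\end{main}

The usual density argument then gives $\mathcal Af(x,t)\to f(x)$ almost everywhere as $t\to0$, for $f\in L^p(\G)$ and $2<p<\infty$.

\begin{remark}
Condition \eqref{nd} holds for block unipotent matrix groups, for maximal unipotent subgroups of split semisimple groups, and for all metabelian groups (Section \ref{ex}). The group $U_n$ of real unipotent upper triangular $n\times n$ matrices has step $n-1$ and derived length $\lceil\log_2n\rceil$. With its standard inner product we can treat every $n\ge5$; see Remark \ref{Un}.
\end{remark}

\begin{remark}
The theorem does not cover all stratified groups. For $d\ge3$ the free groups of step at least four fail \eqref{nd}, and we prove no bound for $\mathcal M$ on them. We also do not claim that the exponent $2$ or the restriction $d\ge6$ is optimal for a given group.
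\end{remark}

\subsection{Sobolev Regularity on $L^2(dxdt)$}
One ingredient of the proof holds without \eqref{nd}. When $s=1$ it is a form of the velocity averaging lemma \cite{GLPS}.

\begin{main}\label{main2}
Let $\G$ be any stratified group with $d\ge3$, and let $\beta<1/2$. For $F\in L^2(\G\times S^{d-1})$, the function $u(x,t)=\int F(x\exp t\omega,\omega)\,d\sigma(\omega)$ satisfies
$$\|u\|_{L^2(\G;\,H^\beta([1,2]))}\le C\|F\|_{L^2(\G\times S^{d-1})}.$$
\end{main}

\section{Nilpotent Groups of Higher Step}

\subsection{Incoming and Outgoing Frequencies}
Write $R(g)f(x)=f(xg)$. For $\xi\in\g^*$ let $\xi_k$ be its restriction to $V_k$, and identify $V_1^*$ with $V_1$. The pullback of the left invariant form $\xi$ by $y\mapsto\exp y$ is $\alpha_\xi(y)\cdot dy$, where
\begin{equation}\label{alpha}
\alpha_\xi(y)\cdot v=\xi(\vartheta_yv),\qquad \vartheta_yv=\int_0^1e^{-r\ad y}v\,dr\qquad(y,v\in V_1).
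\end{equation}
The translation $R(\exp y)$ turns the \emph{incoming} frequency $\xi$ into the \emph{outgoing} frequency $\eta=\xi\circ e^{-\ad y}$. Both $(\xi,y)$ and $(\eta,y)$ are polynomial coordinates on $\g^*\times V_1$, and
\begin{equation}\label{io}
\alpha_\xi(y)=\alpha_\eta(-y),\qquad y\cdot\alpha_\xi(y)=y\cdot\xi_1=y\cdot\eta_1 .
\end{equation}
The average \eqref{def} is stationary on the algebraic set
$$\CC_0=\{(\xi,y):\ y\wedge\alpha_\xi(y)=0\}.$$
If $y\wedge\alpha_\xi(y)$ vanishes identically in $y$, then its linear part gives $\xi_1=0$, and then $\alpha_\xi\equiv0$ by \eqref{io}. Hence under \eqref{nd}
\begin{equation}\label{nz}
y\wedge\alpha_\xi(y)\not\equiv0\qquad\text{for every real or complex }\xi\ne0 .
\end{equation}

A vector field $U$ on $V_1$ acts on functions of $(\xi,y)$ in two ways: as $U\inn$ with $\xi$ fixed, and as $U\out$ with $\eta$ fixed. Put $\zeta_U=\xi(\vartheta_yU)$. Since $U\out\xi=\xi\circ\ad(\vartheta_yU)$, the Maurer--Cartan equation gives
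\begin{equation}\label{MC}
U\out\zeta_{U'}=(U')\inn\zeta_U+\zeta_{[U,U']}.
\end{equation}
The letters $\Omega,\Omega'$ will denote rotation fields $y_i\partial_j-y_j\partial_i$, and $\mathcal E=y\cdot\partial_y$. The $\zeta_\Omega$ are the components of $y\wedge\alpha_\xi(y)$. By \eqref{io} and \eqref{MC},
\begin{equation}\label{rad}
\mathcal E\inn\zeta_\Omega=\eta_1\cdot\Omega y .
\end{equation}

\subsection{Examples}\label{ex}
\begin{itemize}
\item[(i)] In a group of block unipotent matrices, take $y_1,\dots,y_{k-1},v$ in consecutive blocks above the diagonal and let $y=\sum y_i$. Then $(\ad y)^{k-1}v=y_1\cdots y_{k-1}v$. These products span $V_k$.
\item[(ii)] In the maximal unipotent subgroup of a split semisimple group, graded by height, let $y$ be the sum of the simple root vectors. Then $\ad y:V_k\to V_{k+1}$ is onto by $\mathfrak{sl}_2$ theory.
\item[(iii)] If $[\g,\g]$ is abelian, differentiate $(\ad y)^{k-1}v$ in the direction $u$ and antisymmetrize in $u,v$. The result is $k(\ad y)^{k-2}[u,v]$, and these vectors span $V_k$.
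\end{itemize}
Condition \eqref{nd} also passes to direct products and graded quotients.

\medskip\noindent
{\bf Notations.} We write $A\lesssim B$ for $A\le CB$. The positive constants $C,c$ may change from line to line, and $\epsilon>0$ is arbitrarily small. We put $\langle x\rangle=(1+|x|^2)^{1/2}$. The smooth cutoff $0\le\psi\le1$ equals $1$ on $\{|x|\le1/2\}$ and is supported in $\{|x|\le1\}$.

\subsection{Idea of Proof}
Consider functions of frequency $|\xi|\approx N$. By Main Theorem \ref{main2}, the local maximal operator has $L^2$ norm $O(N^\epsilon)$, so any power gain in any $L^p$ would be enough. A similar use of an estimate with $\epsilon$-loss appears in Zahl's work on plane curves \cite{Z}.

We look for the gain near each irreducible subvariety $\CC\subset\CC_0$ separately, and find it in four situations:
\begin{itemize}
\item[(a)] an incoming frequency uses few directions $\omega$;
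\item[(b)] an outgoing frequency uses a set of directions of codimension two;
\item[(c)] the frequency in $t$ is much smaller than $\eta_1$;
\item[(d)] some function linear in $\eta$ has a double zero on the sphere.
\end{itemize}
The first three give a gain in $L^2$. The last gives a gain in $L^6$ by the decoupling theorem \cite{BD}. The central point is that \emph{every} $\CC$ is of one of these types. To prove this we complexify and let the radius tend to zero, so that the sphere degenerates to the cone $y\cdot y=0$. It is there that we use both the nilpotency of $\G$ and the fact that the surface is a quadric.

\medskip\noindent
{\bf Organization.} Section \ref{red} reduces Main Theorem \ref{main1} to one frequency scale. Section \ref{alg} contains the algebra, and Section \ref{pf} the four estimates and their summation. Section \ref{sob}, which uses only Section \ref{sym}, proves Main Theorem \ref{main2}. Standard arguments are collected in the Appendix.

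\section{Reduction to Frequency Localized Operators}\label{red}

\subsection{Symbol Representations}\label{sym}
We use an elementary form of the operator calculus of \cite{NV}. Let $\pi$ be a representation of a simply connected nilpotent group by isometries of a Banach space, and let $\h$ be an ideal of its Lie algebra. For $N\ge1$ put
$$\Op(a)=\int_\h\check a(Y)\,\pi(\exp(Y/N))\,dY,\qquad a(\xi)=\int_\h\check a(Y)e^{i\xi(Y)}dY .$$
Let $S_\delta$ consist of the symbols on $\h^*$ which are supported in a fixed ball and satisfy $|\partial^\gamma a|\lesssim_\gamma\delta^{-|\gamma|}$. We always take $N^{-\epsilon_0}\le\delta\le1$, with $\epsilon_0$ so small that every power $\delta^{-C}$ met below is $O(N^{1/10})$. An operator is \emph{negligible} if its norm is $O(N^{-10})$.

\begin{lemma}\label{calc}
Let $a,b\in S_\delta$.
\begin{itemize}
\item[(i)] $\|\Op(a)\|\le\|\check a\|_1\lesssim\delta^{-C}$, and $\pi(g)\Op(a)\pi(g)^{-1}$ has symbol $\eta\mapsto a(\eta\circ\Ad_g)$.
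\item[(ii)] $\Op(a)\Op(b)=\Op(ab)+O(\delta^{-C}N^{-1})$. The error is negligible if one symbol is constant near the support of the other.
\item[(iii)] For bounded $X\in\h$, both $d\pi(X)\Op(a)$ and $\Op(a)d\pi(X)$ have the form $N\Op(i\xi(X)a)+\Op(a')$, with $a'\in\delta^{-C}S_\delta$ supported in $\operatorname{supp}a$.
\item[(iv)] Let $\pi$ be unitary and $a_\theta\in S_\delta$. If $\int|a_\theta|^2d\mu(\theta)\le B$, where $B\ge\delta^2$ and $\mu$ has mass at most $\delta^{-C}$, then $\int\|\Op(a_\theta)f\|^2d\mu\lesssim B\|f\|^2$.
\item[(v)] Let $U(w)$ be isometries with $U^{-1}\partial_{w_j}U=\tau\,(d\pi(Y(w))+iN\phi(w))$, where $0<|\tau|\le2$ and $Y\in\h$, $\phi\in\R$ are bounded in $C^\infty$. Let $a(\xi,w)$ satisfy the $S_\delta$ conditions in both variables. If $|\xi(Y)+\phi|\gtrsim\delta$ on its support, then
$$\Big\|\int U(w)\Op(a(\cdot,w))\,dw\Big\|\lesssim\delta^{-C}(|\tau|N)^{-k}\qquad(k\le20).$$
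\end{itemize}
\end{lemma}

The proof is in the Appendix. We record one consequence.

\begin{lemma}\label{short}
Let $\pi$ be unitary and $U(t,w)=e^{itg(w)}\pi(\exp tW(w))$, where $g$ is real, $\partial_jW\in\h$, and $W$ and $\partial_jg/N$ are bounded in $C^\infty$. Let $\rho$ be small, and let $b(\xi)$ and $\chi(w)$ satisfy the $S_{\rho^2}$ conditions. Suppose that $|\xi(\partial_jW)+\partial_jg/N|\gtrsim\rho$ on their supports. If $|I|\le\rho^2$, then
$$\int\Big\|\chi(w)\int_IU(t,w)\Op(b)h(t)\,dt\Big\|^2dw\lesssim\rho^{-C}\,\frac{\log 2N}{N}\int_I\|h(t)\|^2dt.$$
\end{lemma}

\begin{proof}
The kernel of $T^*T$ is $\Op(b)^*\int|\chi|^2U(t-t',w)\Op(b)\,dw$. Apply (v) with $\tau=t-t'$ and $Y=\partial_jW+O(\tau)$. The kernel has norm $\lesssim\rho^{-C}\langle N\tau\rangle^{-1}$, and Schur's test applies.
\end{proof}

\subsection{Frequency Decomposition}
In Sections \ref{red} to \ref{pf} we take $\pi=R$ and $\h=\g$. For dyadic $N\ge2$ let $P_N=\Op(\psi(\xi/2)-\psi(\xi))$, and let $P_1=\Op(\psi(\xi/2))$ with $N=1$. Then $\sum_NP_N=\mathrm{Id}$. In the Appendix we deduce Main Theorem \ref{main1} from the following statement.

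\begin{proposition}\label{local}
Under the hypotheses of Main Theorem \ref{main1} there is $p_0>2$ such that, for $2<p<p_0$ and some $c=c(p)>0$,
$$\big\|\sup_{1\le t\le2}|\mathcal AP_Nf(\cdot,t)|\big\|_p\lesssim N^{-c}\|f\|_p.$$
\end{proposition}

Put $m=d-1$. We cover the sphere by finitely many caps, each parametrized in suitable orthonormal coordinates by $\omega(w)=(1,w)/\langle w\rangle$, where $w\in\R^m$ and $|w|\le1$. We write $y=t\omega(w)$.

For dyadic $\delta$, let $\mathbf S_\delta$ consist of the functions $a(\xi,t,w)$ which are supported in $|w|\le1$, satisfy the $S_\delta$ conditions in $(\xi,w)$, and are constant in $t$ on each dyadic interval $I\subset[1,2]$ of length $\delta$. Define
$$T[a]f(t)=\int R(\exp t\omega(w))\Op(a(\cdot,t,w))f\,dw .$$
For $N\ge2$, the operator $\mathcal AP_N$ is a finite sum of operators $T[a_0]$, with $a_0\in\mathbf S_1$ supported in $1/2\le|\xi|\le2$.

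\subsection{Majorizing $L^\infty(dt)$ by Haar Coefficients}
Let $u_J$ be the mean of $u$ over an interval $J$, and set
$$M[a]f=\max\{|(T[a]f)_J|:\ J\subset[1,2]\text{ dyadic},\ |J|=N^{-3}\}.$$
For $u=T[a_0]f$ we have $\|u'(t)\|_p\lesssim N\|f\|_p$ and
$$\sup_t|u|\le M[a_0]f+N^{-3(1-1/p)}\|u'\|_{L^p(dt)}.$$
So Proposition \ref{local} reduces to proving, for large $N$,
\begin{equation}\label{goal}
\|M[a_0]\|_{L^p\to L^p}\lesssim N^{-c}.
\end{equation}
If $T[a](t)$ is negligible for each $t$, then $\|M[a]\|\lesssim N^{-7}$. We discard such terms without further comment.

For a dyadic interval $I\subset[1,2]$, let $\mathbf D(I)$ consist of the functional $u\mapsto u_I$ and the functionals $u\mapsto u_{J'}-u_J$. Here $J\subset I$ is dyadic with $|J|>N^{-3}$, and $J'$ is its left half. Then
\begin{equation}\label{haar}
\max_{J\subset I,\ |J|=N^{-3}}|u_J|\lesssim\log N\Big(\sum_{D\in\mathbf D(I)}|Du|^p\Big)^{1/p}.
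\end{equation}
By the Cauchy--Schwarz inequality,
$$|u_{J'}-u_J|^2\lesssim|J|^{-2\epsilon}\iint_{J\times J}\frac{|u(t)-u(t')|^2}{|t-t'|^{2-2\epsilon}}\,dt\,dt' .$$
Hence $\sum_{D\in\mathbf D(I)}|Du|^2\lesssim N^{7\epsilon}\|u\|^2_{H^{1/2-\epsilon}([1,2])}$.

Now let $u(t)=\int R(\exp t\omega(w))F(w)\,dw$. Suppose $F$ is supported in the unit ball and in a rectangular box, of any orientation, with sides $\ell_1\ge\dots\ge\ell_m$. Apply Proposition \ref{slice} below on the planes parallel to the two longest sides, and the Cauchy--Schwarz inequality in the other variables. This gives
\begin{equation}\label{nik}
\sum_{D\in\mathbf D(I)}\|Du\|_2^2\lesssim N^\epsilon\,\ell_3\cdots\ell_m\int\|F(w)\|_2^2\,dw .
\end{equation}

\section{Subvarieties of the Stationary Set}\label{alg}

\begin{proposition}\label{types}
Assume \eqref{nd} and $d\ge6$. Let $\CC\subset\CC_0$ be an irreducible real algebraic set, contained in neither $\{\xi=0\}$ nor $\{y=0\}$. Let $\II$ be its prime ideal. Then one of the following holds.
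\begin{itemize}
\item[(a)] Some $Q\in\II$ is homogeneous in $y$ and has a coefficient $Q_*(\xi)\notin\II$.
\item[(b)] For some $Q_1,Q_2\in\II$ and some $\Omega,\Omega'$,
$$\Delta:=\Omega\out Q_1\,(\Omega')\out Q_2-(\Omega')\out Q_1\,\Omega\out Q_2\notin\II .$$
\item[(c)] $y\cdot\xi_1\in\II$, and $\eta_1\cdot\Omega y\notin\II$ for some $\Omega$.
\item[(d)] There is a polynomial $F$, linear in $\xi$, such that $F$ and all $\Omega\out F$ lie in $\II$, while some $\Omega\out(\Omega')\out F\notin\II$.
\end{itemize}
If \emph{(a)} fails, there is also $Q_0\in\II$, linear in $\xi$, with $\mathcal E\inn Q_0\notin\II$.
\end{proposition}

\subsection{Two Preliminary Lemmas}
In this subsection all spaces are complexified, and $y\cdot y$ is the bilinear extension of the quadratic form. Put
$$\pi_{\rm in}(\xi,y)=\xi,\qquad\pi_{\rm out}(\xi,y)=(\eta,\ y\cdot y).$$
Call an irreducible closed subvariety $\DD$ of $\{y\wedge\alpha_\xi(y)=0\}$ \emph{full} if:
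\begin{itemize}
\item $\DD\not\subset\{\xi=0\}$;
\item $\DD$ is invariant under all scalings $((\xi_j)_j,y)\mapsto((cr^{-j}\xi_j)_j,ry)$;
\item every component of every fibre of $\pi_{\rm in}|_\DD$ has dimension at least $d-1$;
\item every component of every fibre of $\pi_{\rm out}|_\DD$ has dimension at least $d-2$.
\end{itemize}
By upper semicontinuity of fibre dimension, it is enough to check the last two conditions at a dense set of points. If $(\xi,y)\in\DD$ and $\xi_k$ is the highest nonzero layer of $\xi$, then taking $c=r^k$ and $r\to0$ gives
\begin{equation}\label{lim}
(\xi_k,0)\in\DD .
\end{equation}
The cone $\NN=\{y\cdot y=0\}$ is irreducible and spans $V_1$. Its intersection with a linear hyperplane is a union of cones of dimension $d-2$. Therefore:
\begin{equation}\label{cone}
\begin{minipage}{0.8\textwidth}
a closed subvariety of $\NN$ which has dimension at least $d-2$ and lies in a linear hyperplane contains $0$.
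\end{minipage}
\end{equation}

\begin{lemma}\label{A}
If $\DD$ is full, then $\xi_1=0$ on $\DD$.
\end{lemma}

\begin{proof}
Suppose not. Then the points with $\xi_1\ne0$ are dense in $\DD$.

\emph{Step 1.} Let $\xi_1\neq0$. The fibre of $\DD$ over $\xi$ is a union of hypersurfaces $\{h=0\}$, where $h$ is irreducible and divides all components of $y\wedge\alpha_\xi(y)$. In particular $\deg h\le s$. The linear parts $y\wedge\xi_1$ of these components have no common factor, so $h(0)\ne0$.

By \eqref{io}, $(y\cdot y)\alpha_\xi(y)=(y\cdot\xi_1)y$ on $\{h=0\}$. Hence $\{h=0\}\cap\NN\subset\xi_1^\perp$, and this intersection is empty by \eqref{cone}. A polynomial without zeros on a cone is constant there. So $h$ is constant on $\NN$.

\emph{Step 2.} Let $(\xi,y)\in\DD$ with $y\in\NN$. Approximate it by points $(\xi^n,y^n)\in\DD$ with $\xi^n_1\ne0$. Let $h_n$ be polynomials as in Step 1 with $h_n(y^n)=0$, normalized to have norm one. A subsequence converges to some $h\ne0$ which is constant on $\NN$ and vanishes at $y$. Thus $h=0$ on $\NN$. By Hurwitz's theorem every zero of $h$ is a limit of zeros of the $h_n$, so $\{\xi\}\times\NN\subset\DD$.

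It follows that $\DD\cap\{y\cdot y=0\}=V\times\NN$ for a closed set $V$, and $V\ne\{0\}$ by \eqref{lim}. For $\xi\in V$, the polynomial $y\wedge\alpha_\xi(y)$ vanishes on $\NN$. So does its linear part, whence $\xi_1=0$ on $V$.

\emph{Step 3.} Let $V'\ne\{0\}$ be an irreducible component of $V$. Let $j$ be least such that $\eta_j\not\equiv0$ on $V'\times\NN$. Then on $V'\times\NN$,
\begin{equation}\label{lin}
\eta_1\cdot y=0\quad(\text{if } j=1),\qquad \eta_j([y,V_{j-1}])=0\quad(\text{if } j\ge2).
\end{equation}
The first identity is \eqref{io}. The second follows by differentiating $\eta_{j-1}=0$ along $r\mapsto(\xi,ry)$. When $\eta_j\ne0$, \eqref{lin} is a nontrivial linear condition on $y$.

The set $V\times\NN$ is a union of fibres of $\pi_{\rm out}$. So through a generic point of $V'\times\NN$ there passes a component of such a fibre which lies in $V'\times\NN$. By \eqref{lin} and \eqref{cone}, this component contains a point with $y=0$. That point is $(\eta,0)$, so $\eta\in V'$.

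By density, $V'$ is invariant under $\xi\mapsto\xi\circ e^{-\ad y}$ for all $y\in\NN$. These maps generate the coadjoint action. Since $\xi_1=0$ on $V'$, each $\xi\in V'$ annihilates the ideal generated by $V_1$, which is $\g$. This contradicts $V'\ne\{0\}$.
\end{proof}

\begin{lemma}\label{B}
Assume \eqref{nd} and $d\ge6$. There is no full $\DD$ on which $\xi_1=\eta_1=0$ and
\begin{equation}\label{div}
y'\wedge\alpha_\eta(-y')\text{ is divisible by }y'\cdot y'-y\cdot y,\text{ as a polynomial in }y' .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\DD$ is such a set. By \eqref{lim} we can choose $(\lambda,0)\in\DD$ with $0\ne\lambda\in V_k^*$ and $k$ minimal. Put
$$\DD^*=\{(\xi,y)\in\DD:\ \xi_k=\lambda,\ \xi_j=0\text{ for }j>k\}.$$
This is a union of fibres of $\pi_{\rm in}$, and also of $\pi_{\rm out}$.

For fixed $y$, the set of $\xi$ with $(\xi,y)\in\DD^*$ is bounded. Otherwise a limit of $\xi/|\xi|$, together with \eqref{lim}, would contradict the choice of $k$. So this set is finite, and
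\begin{equation}\label{two}
\dim\DD^*\le d,\qquad\dim\pi_{\rm out}(\DD^*)\le2 .
\end{equation}

Let $\Phi(y)=\lambda\circ e^{-\ad y}$. We claim that the fibre of $\Phi$ through $y$ is the affine space $y+U_y$, where
$$U_y=\{v\in V_1:\ \Phi(ry)\circ\ad v=0\text{ for all }r\}.$$
Each layer of $\Phi$ is homogeneous in $y$. So $\Phi(y+v)=\Phi(y)$ implies $\Phi(r(y+v))=\Phi(ry)$ for all $r$, and differentiating in $r$ gives $v\in U_y$. Conversely, let $v\in U_y$. Then $r\mapsto\Phi(ry)$ solves $\dot\eta=-\eta\circ\ad(y+v)$ with $\eta(0)=\lambda$. Hence it equals $\Phi(r(y+v))$, and the claim follows.

The first layer $\Phi_1(y)$ is a nonzero multiple of $\lambda\circ(\ad y)^{k-1}|_{V_1}$, so $\Phi_1\not\equiv0$ by \eqref{nd}. Let $Z$ be a component of the fibre of $\DD$ over $\lambda$. It has dimension at least $d-1$ and lies in $\{\Phi_1=0\}$, so it is a component of that hypersurface. For generic $y\in Z$, the irreducible set $y+U_y\subset\{\Phi_1=0\}$ therefore lies in $Z$. By \eqref{two}, $\dim U_y\ge d-3$.

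On $y+U_y$ the frequency $\eta=\Phi(y)\neq0$ is constant. By \eqref{nz} and \eqref{div}, the quadratic form takes only finitely many values on $y+U_y$, so it is constant there. This means that $U_y\subset U_y^\perp$ and $y\in U_y^\perp$. Thus $d-3\le\dim U_y\le d/2$, which is impossible for $d\ge7$.

If $d=6$, we get $U_y=U_y^\perp\ni y$. Hence $0\in y+U_y$, and $\Phi(y)=\lambda$ for generic $y\in Z$. Then $Z\subset y+U_y$, which is impossible because $\dim Z=5$.
\end{proof}

\subsection{Proof of Proposition \ref{types}}
Suppose that (a) fails. If all $(\mathcal E\inn)^k\zeta_\Omega$ were in $\II$, then so would be all homogeneous parts in $y$ of the $\zeta_\Omega$, and hence all their coefficients. This contradicts \eqref{nz}. So one of these polynomials serves as $Q_0$.

Let $\mathbb K$ be the function field of the Zariski closure of $\pi_{\rm in}(\CC)$. The prime ideal $\II\,\mathbb K[y]$ is nonzero, and it contains no nonzero homogeneous polynomial. A variety of dimension at most $d-2$ lies in a proper cone. So this ideal is generated by one irreducible, inhomogeneous polynomial $h$. In particular the generic fibre of $\pi_{\rm in}$ on the complexification $\CC_{\mathbb C}$ has dimension $d-1$.

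Suppose that (b) fails too. At a generic point, the differentials of the elements of $\II$ then have rank at most one on the tangent space of the sphere $\{\eta\text{ and }y\cdot y\text{ fixed}\}$. So the generic fibre of $\pi_{\rm out}$ on $\CC_{\mathbb C}$ has dimension at least $d-2$. Let $\DD$ be the closure of the union of all scalings of $\CC_{\mathbb C}$. Then $\DD$ is full, and $\xi_1=0$ on $\DD$ by Lemma \ref{A}.

Suppose that (c) fails as well. Then $y\wedge\eta_1$ and $y\cdot\eta_1$ vanish on $\CC$, so $\eta_1=0$ on $\CC$ and on $\DD$. By \eqref{rad}, $h$ divides both $\zeta_\Omega$ and $\mathcal E\inn\zeta_\Omega$. Since $h$ is inhomogeneous, it does not divide $\mathcal Eh$, and therefore $h^2$ divides $\zeta_\Omega$. Thus all $(\Omega')\inn\zeta_\Omega$ lie in $\II$. By \eqref{MC}, so do all $\Omega\out\zeta_{\Omega'}$.

If (d) also fails, induction shows that all iterated derivatives of the $\zeta_\Omega$ by the fields $(\Omega')\out$ lie in $\II$. Then for $(\xi,y)\in\CC$ with $y\neq0$, the polynomial $y'\wedge\alpha_\eta(-y')$ vanishes on the whole sphere $|y'|=|y|$. So \eqref{div} holds at these points. It is a Zariski closed condition which is invariant under scaling, so it holds on $\DD$. This contradicts Lemma \ref{B}.\qed

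\begin{remark}\label{Un}
Only Lemma \ref{B} requires $d\ge6$. The rest of the paper works for $d\ge4$. For $U_n$ with its standard inner product, \eqref{div} is impossible for $\eta\ne0$, as follows. The top layer $\lambda$ of $\eta$ would satisfy $y\wedge\alpha_\lambda(y)=0$ on $\NN$. The $j$th component of $\alpha_\lambda$ does not involve $y_j$, and has degree at most one in each other variable. It would vanish on $\{\sum_{i\ne j}y_i^2=0\}$, and hence identically, contradicting \eqref{nz}. So the conclusion of Main Theorem \ref{main1} holds on $U_n$ for all $n\ge5$.
\end{remark}

\section{Proof of Main Theorem \ref{main1}}\label{pf}

\subsection{Cutoff Functions}
For a polynomial $Q(\xi,y)$ and dyadic $\delta$, define
$$\psi_\delta[Q](\xi,t,w)=\psi\Big(\frac{Q(\xi,t_I\omega(w))}{K\delta}\Big)\qquad(t\in I).$$
Here $I$ is dyadic of length $\delta$, and $t_I$ is its left endpoint. If $Q$ is homogeneous in $y$ we replace $t_I$ by $1$, so that the cutoff does not depend on $t$. Choose the constant $K$ so large that, for $|\xi|\le2$, the cutoff equals $1$ where $|Q|\le\delta$ and within distance $\delta$ of $\{Q=0\}$. It vanishes where $|Q|\ge C\delta$.

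To each $\CC$ in Proposition \ref{types} we attach a polynomial $\Gamma\notin\II$ and a cutoff $\chi_\delta$, according to the first alternative that holds:
\begin{align*}
\text{(a)}\quad&\Gamma=Q_*,&&\chi_\delta=\psi_\delta[Q];\\
\text{(b)}\quad&\Gamma=\Delta\cdot\mathcal E\inn Q_0,&&\chi_\delta=\psi_\delta[Q_0]\,\psi_\delta[Q_1]\,\psi_\delta[Q_2];\\
\text{(c)}\quad&\Gamma=\eta_1\cdot\Omega y,&&\chi_\delta=\psi_\delta[y\cdot\xi_1];\\
\text{(d)}\quad&\Gamma=\Omega\out(\Omega')\out F\cdot\mathcal E\inn Q_0,&&\chi_\delta=\psi_\delta[Q_0]\,\psi_\delta[F]\textstyle\prod_\Omega\psi_\delta[\Omega\out F].
\end{align*}
In all cases $\chi_\delta=1$ within distance $\delta$ of $\CC$.

\begin{proposition}\label{gain}
There is $p_\CC>2$ such that for $2<p<p_\CC$ there are $c,C>0$ with the following property. Let $\delta\le\rho^{100}$, and let $b\in\mathbf S_\rho$ be supported in $\{|\xi|\le2,\ |\Gamma|\ge\rho\}$. Then
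$$\|M[\chi_\delta b]\|_{L^p\to L^p}\lesssim\delta^c\rho^{-C}N^\epsilon .$$
\end{proposition}

We write $A\lessapprox B$ for $A\lesssim\rho^{-C}N^\epsilon B$, and put $a=\chi_\delta b$. We may assume that $\rho$ is small. At a cost $\rho^{-C}$ we may also assume that $b\in\mathbf S_{\rho^2}$ is supported in one interval $t\in I_0$ of length $\rho^2$ and in one ball of radius $\rho^2$ in $(\xi,w)$.

The $L^\infty$ norm of $M[a]$ is $O(\delta^{-C})$. By interpolation it suffices to prove
\begin{align}
\|M[a]\|_{2\to2}&\lessapprox\delta^c&&\text{in cases (a), (b), (c)},\label{L2}\\
\|M[a]\|_{2\to2}\lessapprox1\quad\text{and}\quad\|M[a]\|_{6\to6}&\lessapprox\delta^c&&\text{in case (d)}.\label{L6}
\end{align}
In cases (b) and (d), let $a_I(\xi,w)$ be the value of $a$ on a dyadic interval $I\subset I_0$ of length $\delta$. On the support of $b$ we have $|\partial_tQ_0(\xi,t\omega)|\gtrsim\rho$ throughout $I_0$. Hence
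\begin{equation}\label{count}
\sum_I|a_I(\xi,w)|^2\lesssim\rho^{-1}.
\end{equation}

\subsection{Three $L^2$ Estimates}

\begin{proof}[Proof of \eqref{L2} in case \emph{(a)}]
The symbol does not depend on $t\in I_0$. For fixed $\xi$, the polynomial $w\mapsto Q(\xi,(1,w))$ has a coefficient of size at least $\rho$. It is $O(\delta)$ on the support of $a$. The sublevel set estimate for polynomials gives $\int|a|^2dw\lesssim(\delta/\rho)^c$. By Lemma \ref{calc}(iv),
$$\int\|\Op(a(\cdot,w))f\|_2^2\,dw\lesssim(\delta/\rho)^c\|f\|_2^2 .$$
Now apply \eqref{haar} and \eqref{nik}.
\end{proof}

\begin{proof}[Proof of \eqref{L2} in case \emph{(b)}]
Take a smooth partition of unity $\sum\beta_\theta(\eta)=1$, $\beta_\theta\ge0$, on cubes of side $\delta$ with centres $\eta_\theta$. Put
$$a_{I,\theta}=a_I(\xi,w)\,\beta_\theta(\xi\circ e^{-t_I\ad\omega(w)}),\qquad u_{I,\theta}=T[a_{I,\theta}]f .$$
For $t\in I$ the outgoing frequency of $u_{I,\theta}(t)$ is $\eta_\theta+O(\delta)$. By Lemma \ref{calc}(i) and (ii), $u_{I,\theta}(t)=\Op(\tilde\beta_\theta)u_{I,\theta}(t)$ up to a negligible term, where the $\tilde\beta_\theta\in S_\delta$ have boundedly overlapping supports. By the dual form of Lemma \ref{calc}(iv) and by \eqref{haar},
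$$\|M[a]f\|_2^2\lessapprox\sum_{I,\theta}\sum_{D\in\mathbf D(I)}\|Du_{I,\theta}\|_2^2 .$$

Fix $I$ and $\theta$, and regard $Q_1,Q_2$ as functions of $w$ with $\eta=\eta_\theta$ and $t=t_I$. On the $w$-support of $a_{I,\theta}$ they are $O(\delta)$, and $|\nabla Q_1\wedge\nabla Q_2|\gtrsim\rho$. By the implicit function theorem, this support meets $\lessapprox\delta^{-(m-2)/2}$ cubes of side $\delta^{1/2}$. In each such cube it lies within $\rho^{-C}\delta$ of an affine subspace of dimension $m-2\ge1$. So it is covered by $\lessapprox\delta^{-(m-5/2)}$ boxes with sides $\delta^{1/2},\delta,\dots,\delta$.

Split the support into disjoint pieces, one in each box. Apply \eqref{nik} to each piece, with $\ell_3\cdots\ell_m=\delta^{m-2}$, and sum by the Cauchy--Schwarz inequality. We get
$$\sum_{D\in\mathbf D(I)}\|Du_{I,\theta}\|_2^2\lessapprox\delta^{1/2}\int\|\Op(a_{I,\theta}(\cdot,w))f\|_2^2\,dw .$$
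Summing by \eqref{count} and Lemma \ref{calc}(iv) gives $\|M[a]f\|_2^2\lessapprox\delta^{1/2}\|f\|_2^2$.
\end{proof}

\begin{proof}[Proof of \eqref{L2} in case \emph{(c)}]
Again the symbol does not depend on $t\in I_0$. Let $u=T[a]f$. Since $\xi(\omega)=O(\delta)$ on the support of $a$, Lemma \ref{calc}(iii) gives $u'=NT[\tilde a]f$. Here $\tilde a\in\mathbf S_\delta$ is supported in $\operatorname{supp}a$, and $|\tilde a|\lesssim\delta$.

For $t\in I_0$, the outgoing frequencies of $u$ and $u'$ lie in a fixed ball of radius $O(\rho^2)$. On this ball $|\eta_1\cdot\partial_j\omega(w)|\gtrsim\rho$, for one index $j$ and all relevant $w$. Insert a cutoff to this ball on the left, and use the adjoint of Lemma \ref{short} together with Lemma \ref{calc}(iv). This yields
$$\int_{I_0}\|u\|_2^2\,dt\lessapprox N^{-1}\|f\|_2^2,\qquad\int_{I_0}\|u'\|_2^2\,dt\lessapprox\delta^2N\|f\|_2^2 .$$
Since $\sup_{I_0}|u|^2\le|I_0|^{-1}\int|u|^2+2\int|u||u'|$, we obtain $\|M[a]f\|_2^2\lessapprox\delta\|f\|_2^2$.
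\end{proof}

\subsection{An $L^6$ Estimate}
We use cone decoupling \cite[Theorem 1.2]{BD} in the following form. Let $\nu$ run through an $\ell$-separated subset of $[-1,1]$. Suppose $v_\nu$ has Fourier support in the $\ell^2$-neighbourhood of $\{r(\mu^2/2,-\mu,1):1\le r\le2,\ |\mu-\nu|\le\ell\}\subset\R^3$. Then
$$\Big\|\sum v_\nu\Big\|_6\lesssim\ell^{-\epsilon}\Big(\sum\|v_\nu\|_6^2\Big)^{1/2}.$$
The iteration in the next proof is that of Pramanik and Seeger \cite{PS}.

\begin{lemma}\label{dec}
Let $\kappa=\delta^{1/2}$, and let $Y(\nu)\in\g$ be a curve bounded in $C^3$. Let $\nu$ run through a $\kappa$-separated subset of an interval of length $\kappa^{8/27}$. Suppose that $\beta_\nu\in S_\delta$ satisfies $\|\check\beta_\nu\|_1\lesssim1$ and is supported in
$$\Pi_\nu(\kappa)=\{|\eta|\lesssim1,\ |\eta(Y(\nu))|\lesssim\kappa^2,\ |\eta(Y'(\nu))|\lesssim\kappa,\ |\eta(Y''(\nu))|\gtrsim\rho\}.$$
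Then $\|\sum\Op(\beta_\nu)v_\nu\|_{L^6(\G)}\lessapprox(\sum\|v_\nu\|^2_{L^6(\G)})^{1/2}$.
\end{lemma}

\begin{proof}
We first prove decoupling into the sets $\Pi_\nu(\kappa)$ on the vector space $\g$. If $|\nu-\nu'|\le\ell$ and $\kappa\le\ell\ll\rho$, then $\Pi_\nu(\kappa)\subset\Pi_{\nu'}(\ell)$, up to a change of the implied constants.

Consider an interval of length $\ell$ with centre $\nu_0$, and the linear map
$$\eta\mapsto(z_0,z_1,z_2)=\big(\eta(Y(\nu_0)),\ \eta(Y'(\nu_0)),\ \eta(Y''(\nu_0))\big).$$
For $\mu=\nu-\nu_0$, Taylor's formula shows that this map sends $\Pi_\nu(\ell^{3/2})$ into
$$\{|z_0+\mu z_1+\mu^2z_2/2|\lesssim\ell^3,\quad|z_1+\mu z_2|\lesssim\ell^{3/2},\quad\rho\lesssim|z_2|\lesssim1\}.$$
After a dyadic splitting in $z_2$, these are the sets in cone decoupling at scale $\ell^{3/2}$, up to factors $\rho^{-C}$. Decoupling lifts to preimages under a linear map by Fubini's theorem. (If the map is not onto, first tensor with a function of three more variables with small Fourier support.) So we can decouple from scale $\ell$ to scale $\ell^{3/2}$. Three such steps lead from $\kappa^{8/27}$ to $\kappa$.

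Next we transfer the inequality to $\G$. Let $\lambda=\kappa^{-C_0}$ with $C_0$ large, and put $v^x(X)=v(x\exp(X/N))1_{|X|\le2\lambda}$. For $|Z|\le\lambda$,
$$\Op(\beta)v\,(x\exp(Z/N))=\int\check\beta\big(N\log(e^{-Z/N}e^{X/N})\big)\,v(x\exp(X/N))\,dX .$$
Replace the argument of $\check\beta$ by $X-Z$, and restrict to $|X|\le2\lambda$. This changes the kernel by $O(\kappa^{10})$ in $L^1(dX)$. So the left side equals $\beta(D)v^x(Z)$, up to an error of norm $O(\kappa^{10}\|v\|_6)$ in $L^6(dx)$. Now average the sixth power over $|Z|\le\lambda$, apply the Euclidean inequality for each $x$, and use Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{L6}]
The $L^2$ bound follows from \eqref{haar}, \eqref{nik}, \eqref{count} and Lemma \ref{calc}(iv).

For the $L^6$ bound, regard $F$ as a function of $(\eta,t,w)$, linear in $\eta$. On the support of $a$ we have $F=O(\delta)$, $\nabla_wF=O(\delta)$ and $|\nabla_w^2F|\gtrsim\rho$. The support has diameter $O(\rho^2)$. So after a rotation of the $w$-coordinates we may assume that $|\partial_{w_1}^2F|\gtrsim\rho$ there.

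Partition the $w$-space into cubes $\theta$ of side $\kappa=\delta^{1/2}$ with centres $w_\theta$, and put
$$u_{I,\theta}(t)=\int_\theta R(\exp t\omega(w))\Op(a_I(\cdot,w))f\,dw .$$
By \eqref{nik}, \eqref{count} and Lemma \ref{calc}(iv),
$$\sum_{I,\theta}\sum_{D\in\mathbf D(I)}\|Du_{I,\theta}\|_2^2\lessapprox\kappa^{m-2}\|f\|_2^2 .$$
Each factor of $\chi_\delta$ is a bump function of a \emph{linear} form in $\xi$. Its kernel is therefore a measure of bounded mass. Hence $\|\check a_I\|_1\lessapprox1$ and $\|Du_{I,\theta}\|_\infty\lessapprox\kappa^m\|f\|_\infty$. Interpolation gives
\begin{equation}\label{pieces}
\sum_{I,\theta}\sum_{D\in\mathbf D(I)}\|Du_{I,\theta}\|_6^6\lessapprox\kappa^{5m-2}\|f\|_6^6 .
\end{equation}

For $t\in I$, the outgoing frequencies $\eta$ of $u_{I,\theta}(t)$ satisfy
$$|F|\lesssim\kappa^2,\qquad|\partial_{w_1}F|\lesssim\kappa,\qquad|\partial^2_{w_1}F|\gtrsim\rho\qquad\text{at }(\eta,t_I,w_\theta).$$
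The first bound uses that the \emph{full} gradient $\nabla_wF$ is $O(\delta)$ on the support. Thus $Du_{I,\theta}=\Op(\beta_{I,\theta})Du_{I,\theta}$ up to a negligible term. Here $\beta_{I,\theta}$ is a fixed bump function times cutoffs in these three linear forms, and so its kernel has bounded $L^1$ norm.

Group the cubes into blocks of $n\approx\kappa^{-19/27}$ consecutive cubes in the $w_1$-direction. Lemma \ref{dec} applies in each block, and there are $O(\kappa^{-m}/n)$ blocks. By H\"older's inequality,
$$\Big\|\sum_\theta Du_{I,\theta}\Big\|_6^6\lessapprox(\kappa^{-m}/n)^5\,n^2\sum_\theta\|Du_{I,\theta}\|_6^6 .$$
Together with \eqref{haar} and \eqref{pieces}, this gives
$$\|M[a]f\|_6^6\lessapprox\kappa^{-2}n^{-3}\|f\|_6^6\approx\kappa^{1/9}\|f\|_6^6.\qedhere$$
\end{proof}

This completes the proof of Proposition \ref{gain}.

\subsection{Proof of \eqref{goal}}
Start with the irreducible components of $\CC_0$. Whenever a set $\CC$ has been listed, list after it the irreducible components of $\CC\cap\{\Gamma=0\}$. Omit all sets contained in $\{\xi=0\}$ or in $\{y=0\}$; these lie at a positive distance from the support of $a_0$. The dimension drops at each stage, so we obtain a finite list $\CC_1,\dots,\CC_r$. Denote the attached polynomials and cutoffs by $\Gamma_j$ and $\chi^j_\delta$.

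Let $p_0=\min_jp_{\CC_j}$, and fix $2<p<p_0$. With $\epsilon_1,\gamma>0$ small, choose dyadic numbers
$$\delta_1\approx N^{-\epsilon_1},\qquad\rho_j\approx\delta_j^\gamma,\qquad\delta_{j+1}\approx\rho_j^\gamma .$$
Put $\phi_j=\chi^j_{\delta_j}\cdot(1-\psi_{\rho_j}[\Gamma_j])$. Then
\begin{equation}\label{split}
a_0=\sum_{j=1}^ra_0\,\phi_j\prod_{i>j}(1-\phi_i)+a_0\prod_{i=1}^r(1-\phi_i).
\end{equation}
The $j$th term is $\chi^j_{\delta_j}b_j$, where $b_j\in\mathbf S_{\rho_j}$ is supported in $\{|\Gamma_j|\ge\rho_j\}$. If $\gamma$ is small, Proposition \ref{gain} bounds its contribution by $\delta_j^{c/2}N^\epsilon$. For small $\epsilon$ this is a negative power of $N$.

It remains to treat the last term of \eqref{split}. We claim that if $z\in\operatorname{supp}a_0$ is within $\delta_j$ of $\CC_j$, then $\phi_i(z)=1$ for some $i\ge j$. Indeed $\chi^j_{\delta_j}(z)=1$. If $\phi_j(z)\ne1$, then $|\Gamma_j(z)|\lesssim\rho_j$. By the {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, $z$ is then within $C\rho_j^c\le\delta_{j+1}$ of $\CC_j\cap\{\Gamma_j=0\}$, provided $\gamma$ is small. So $z$ is within $\delta_i$ of some $\CC_i$ with $i>j$. The claim follows by downward induction.

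Thus the last term is supported at distance at least $\delta_1$ from $\CC_0$. By the {\L}ojasiewicz inequality again, $|y\wedge\alpha_\xi(y)|\gtrsim\delta_1^C$ on its support. After a smooth partition, one of the functions $\xi(\vartheta_y\partial_j\omega)$ is $\gtrsim\delta_1^C$ in absolute value. Since
$$R(\exp y)^{-1}\partial_{w_j}R(\exp y)=t\,dR(\vartheta_y\partial_j\omega),$$
Lemma \ref{calc}(v) shows that this term is negligible when $\epsilon_1$ is small. This proves \eqref{goal} and Proposition \ref{local}.\qed

\section{$L^2$ Sobolev Regularity, Proof of Main Theorem \ref{main2}}\label{sob}

\subsection{Estimate on a Segment}
Let $\pi$ be a unitary representation of the free nilpotent group of step $s\ge2$ with generators $X_0,X_1$. Put $W(w)=X_0+wX_1$ and $\mathsf P=-i\,d\pi(X_1)$. Fix constants $C_j$. Let $L>0$, and let $g$ be a real function on $[-2,2]$ with $|g^{(j)}|\le C_jL$ for $j\ge2$. Define the self-adjoint operators $H(w)$ by
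$$e^{itH(w)}=e^{itg(w)}\pi(\exp tW(w)).$$
Let $E$ be the spectral projection of $\mathsf P$ onto
$$\Xi=\{x\in\R:\ |x+g'(w)|\ge L\text{ for all }|w|\le2\}.$$
Let $k(L)$ be the least constant such that, for all such $\pi$ and $g$,
\begin{equation}\label{kL}
\int_{-1}^1\Big\|\int_0^1e^{itH(w)}Eh(t)\,dt\Big\|^2dw\le k(L)\int_0^1\|h(t)\|^2dt .
\end{equation}

\begin{proposition}\label{seg}
For every $0<q<1$ we have $k(L)\lesssim L^{-q}$.
\end{proposition}

\begin{proof}
Clearly $k\le2$. So it suffices to show that there are $C_1$ and $L_0$, independent of $A$, with the following property:
\begin{equation}\label{ind}
\begin{minipage}{0.8\textwidth}
if $L\ge L_0$ and $k(L')\le AL'^{-q}$ for all $L'\le L/2$, then $k(L)\le(A/2+C_1)L^{-q}$.
\end{minipage}
\end{equation}
Twisting $\pi$ by a character, we may assume that $g(0)=g'(0)=0$. Then $|g'|\lesssim L$.

We use the calculus on the ideal $\h=\R X_1\oplus V_2\oplus\dots\oplus V_s$, and write $\xi_1=\xi(X_1)$. Decompose the identity dyadically as $\sum_{N\ge L}\Op(b_N)$. Here $b_N$ is supported in $|\xi|\le2$, and also in $|\xi|\ge1/2$ if $N>L$. Let $k_N$ be the best constant in \eqref{kL} with $\Op(b_N)E$ in place of $E$. With $B\ge2$ to be chosen, put
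$$(\Lambda,\mathbf A)=(L,\ AL^{-q})\quad\text{if }N\le L^B,\qquad(\Lambda,\mathbf A)=(N,\ 1)\quad\text{if }N>L^B .$$
With $\epsilon_1,\gamma$ small, let $\delta_1=\Lambda^{-\epsilon_1}$ and $\rho_k=\delta_{k-1}^\gamma$ for $2\le k\le s$. Let $\delta_k=\rho_k^\gamma$ for $2\le k<s$, and $\delta_s=1$. We shall prove that, with $c>0$ independent of $B$,
\begin{equation}\label{kN}
k_N\lesssim\Lambda^{-c}\mathbf A+\Lambda^{-1+C\epsilon_1}.
\end{equation}
Take $c\le1/2$ and $B=2/c$. Summing $k_N^{1/2}$ over $N$ then gives
$$k(L)\lesssim(\log L)^2\big(AL^{-q-c}+L^{-1+C\epsilon_1}\big),$$
which implies \eqref{ind}.

\smallskip\noindent
{\bf Rescaling.} Let $b\in S_{\delta_1}$. Let $I\subset[0,1]$ and $J\subset[-1,1]$ be intervals with $|J|\le1$, and put $\mu=|I||J|$. We claim that
\begin{equation}\label{resc}
\begin{split}
&\int_J\Big\|\int_Ie^{itH}\Op(b)Eh\,dt\Big\|^2dw\\
&\qquad\lesssim\mu^{1-q}\mathbf A\int_I\|\Op(b)Eh\|^2dt+\delta_1^{-C}\Lambda^{-2}\int_I\|h\|^2dt .
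\end{split}
\end{equation}
For $N>L^B$ this is the Cauchy--Schwarz inequality. For $N\le L^B$, let $E'$ be the spectral projection onto the $L/2$-neighbourhood of $\Xi$. Choose a smooth $m_0$ such that $m_0(x/L)$ equals $1$ on $\Xi$ and is supported in that neighbourhood. We can take $1-m_0$ in a bounded subset of $C_c^\infty$. By Lemma \ref{calc}(iii), $\|[\mathsf P,\Op(b)]\|\lesssim\delta_1^{-C}$. Fourier inversion for $1-m_0$ then gives
$$\|(1-E')\Op(b)E\|\le\|[m_0(\mathsf P/L),\Op(b)]\|\lesssim\delta_1^{-C}L^{-1}.$$
On the range of $E'$, map $I\times J$ affinely onto $[0,1]\times[-1,1]$. With $w_J$ the centre of $J$, the new data are
$$|I|W(w_J),\qquad\tfrac\mu2X_1,\qquad|I|\,g\big(w_J+\tfrac12|J|w\big).$$
They are admissible with $L'=\mu L/4$, and the resulting constant is $\frac\mu2k(\mu L/4)\lesssim\mu^{1-q}AL^{-q}$. This proves \eqref{resc}.

\smallskip\noindent
{\bf The first layer.} Suppose that $N\le L/\delta_1$. We have $E=m_0(\mathsf P/L)E$. By Lemma \ref{calc}(ii), in the form noted in its proof, we may multiply $b_N$ by $m_0(N\xi_1/L)$, with error $O(\delta_1^{-C}/N)$. On the new support $|\xi_1+g'(w)/N|\ge\delta_1/2$. Split $[0,1]$ into intervals of length $\delta_1^2$ and apply Lemma \ref{short}. This gives $k_N\lesssim\delta_1^{-C}N^{-1}\log N$, as required.

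If $N>L/\delta_1$, then $|g'|/N\lesssim\delta_1$. The same argument treats the part of $b_N$ where $|\xi_1|\ge C\delta_1$. The rest of $b_N$ is a sum over $2\le k\le s$ of symbols $b\in S_{\delta_1}$ supported in
$$|\xi_{k-1}|\lesssim\delta_{k-1},\qquad|\xi_k|\gtrsim\delta_k .$$

\smallskip\noindent
{\bf The higher layers.} Fix such $k$ and $b$, and write $\delta=\delta_{k-1}$, $\rho=\rho_k$. Let $\Theta_w(\xi)$ be the restriction of $\xi\circ\ad W(w)$ to the $(k-1)$th layer of $\h$. It has the form $\Theta^0+w\Theta^1$, with $|\Theta^0|+|\Theta^1|\gtrsim|\xi_k|\gtrsim\delta_k$.

Partition $b=\sum b_\theta$ smoothly into cubes of side $\rho$. Partition $[-1,1]$ into intervals $J$ of length about $\rho$. Write $\theta\sim J$ if $|\Theta_w(\xi)|\le\rho$ somewhere on $\operatorname{supp}b_\theta\times J$.

For each $\theta$ there are $O(1/\delta_k)$ intervals $J\sim\theta$. So the symbols $b_J=\sum_{\theta\sim J}b_\theta$ satisfy $\sum_J|b_J|^2\lesssim1/\delta_k$. Apply \eqref{resc} to each $b_J$ with $I=[0,1]$, and sum by Lemma \ref{calc}(iv). The related pairs contribute at most
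\begin{equation}\label{near}
C\delta_k^{-1}\rho^{1-q}\mathbf A+C\delta_1^{-C}\Lambda^{-2}.
\end{equation}

There are $O(\rho^{-C})$ unrelated pairs. Fix one, and restrict $t$ to an interval of length $\rho^2$, at a further cost $\rho^{-C}$. Split this interval into intervals $I$ of length about $\delta$, and put
$$u_I(w)=\int_Ie^{itH(w)}\Op(b_\theta)Eh(t)\,dt\qquad(w\in J).$$
We have
$$(\xi\circ e^{-\tau\ad W})_{k-1}=\xi_{k-1}-\tau\Theta_w(\xi)+O(\tau^2).$$
So for $C\delta/\rho\le|\tau|\le\rho^2$, the flow moves $\operatorname{supp}b_\theta$ off itself. Then $\Op(b_\theta)^*e^{i\tau H}\Op(b_\theta)$ is negligible, by Lemma \ref{calc}(i) and (ii). Hence $\|\sum_Iu_I\|^2\lesssim\rho^{-1}\sum_I\|u_I\|^2$, up to a negligible term. By \eqref{resc}, the unrelated pairs contribute at most
\begin{equation}\label{far}
C\rho^{-C}\delta^{1-q}\mathbf A+C\delta_1^{-C}\Lambda^{-2}.
\end{equation}
If $\gamma$ is small in terms of $1-q$, then \eqref{near} and \eqref{far} give \eqref{kN}.
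\end{proof}

Take $h(t)=e^{-it\nu}f$ in \eqref{kL}, and sum over $\nu\in\mathbb Z$ with weights $\langle\nu\rangle^{-2}$. The spectral theorem then gives
\begin{equation}\label{res}
\int_{-1}^1\|\langle H(w)\rangle^{-1}Ef\|^2dw\lesssim L^{-q}\|f\|^2 .
\end{equation}

\subsection{Estimate on a Plane}
Let $\G$ be any stratified group with $d\ge3$.

\begin{proposition}\label{slice}
Let $\beta<1/2$. Let $\Sigma$ be the intersection of $\{|w|\le1\}$ with an affine two-plane in $\R^m$, with its area measure $dw$. Then, uniformly in $\Sigma$,
$$\Big\|\int_\Sigma R(\exp t\omega(w))F(w)\,dw\Big\|^2_{L^2(\G;H^\beta([1,2]))}\lesssim\int_\Sigma\|F(w)\|_2^2\,dw .$$
\end{proposition}

\begin{proof}
For $v\in V_1$ put $\mathsf P(v)=-i\,dR(v)$. Fix $|\tau|\ge1$, and let
$$g(w)=-\tau\langle w\rangle,\qquad H(w)=\mathsf P((1,w))+g(w).$$
We first show that for every $q<1$,
\begin{equation}\label{avg}
\int_\Sigma\|\langle H(w)\rangle^{-1}f\|^2dw\lesssim|\tau|^{-q}\|f\|^2 .
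\end{equation}
Use orthonormal coordinates $w_1,w_2$ on the plane, and let $\mathsf P_1,\mathsf P_2$ be their coefficients in $H$. On bounded sets the Hessian of $g$ is definite and of size $|\tau|$. Let $\mathcal K(\ell)$ be the best constant in \eqref{avg} for squares of side $\ell\le1$, within a fixed bounded region, in place of $\Sigma$. Then $\mathcal K(\ell)\le\ell^2$.

Split such a square into $B^2$ squares $\theta$ of side $\ell'=\ell/B$, with centres $w_\theta$. Divide $\R$ into intervals of length $|\tau|\ell'$. Let $\Pi_{j,\theta}$ be the spectral projection of $\mathsf P_j$ onto the union of those intervals which lie within $K|\tau|\ell'$ of $-\partial_jg(w_\theta)$, where $K$ is a large constant.

On each segment of $\theta$ parallel to the $w_j$-axis we apply \eqref{res}, after rescaling, with $L=|\tau|\ell'^2$. This gives
$$\int_\theta\|\langle H\rangle^{-1}(1-\Pi_{j,\theta})f\|^2dw\lesssim\ell'^2(|\tau|\ell'^2)^{-q}\|f\|^2\le|\tau|^{-q}\|f\|^2 .$$
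On $\theta$ we write
$$f=(1-\Pi_{1,\theta})f+(1-\Pi_{2,\theta})\Pi_{1,\theta}f+\Pi_{2,\theta}\Pi_{1,\theta}f .$$
Let $\Delta_1,\Delta_2$ range over the intervals of our division. Although $\mathsf P_1$ and $\mathsf P_2$ do not commute,
$$\sum_{\Delta_1,\Delta_2}\|1_{\Delta_2}(\mathsf P_2)1_{\Delta_1}(\mathsf P_1)f\|^2=\|f\|^2 .$$
Since $\nabla g/\tau$ is bi-Lipschitz, each pair $(\Delta_1,\Delta_2)$ occurs for $O(1)$ squares $\theta$. So $\sum_\theta\|\Pi_{2,\theta}\Pi_{1,\theta}f\|^2\lesssim\|f\|^2$. Therefore
$$\mathcal K(\ell)\le C_2\,\mathcal K(\ell/B)+CB^2|\tau|^{-q},$$
with $C_2$ independent of $B$. Iterating $\lceil\log|\tau|/\log B\rceil$ times gives $\mathcal K(1)\lesssim_B|\tau|^{-q+\log C_2/\log B}$. As $B$ and $q<1$ are arbitrary, \eqref{avg} follows.

Now let $u(t)$ be the function in the statement, and let $\chi\in C_c^\infty(\R)$ equal $1$ on $[1,2]$. Then
$$\widehat{\chi u}(\tau)=\int_\Sigma\hat\chi\big(\tau-\mathsf P(\omega(w))\big)F(w)\,dw,\qquad\mathsf P(\omega(w))-\tau=H(w)/\langle w\rangle .$$
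Use $|\hat\chi(x)|\lesssim\langle x\rangle^{-2}$, the Cauchy--Schwarz inequality, and \eqref{avg}, which is trivial for $|\tau|\le1$. We obtain
$$\|\widehat{\chi u}(\tau)\|_2^2\lesssim\langle\tau\rangle^{-q}\int_\Sigma\big\|\langle\tau-\mathsf P(\omega(w))\rangle^{-1}F(w)\big\|_2^2\,dw .$$
Multiply by $\langle\tau\rangle^q$, integrate in $\tau$, and take $q\ge2\beta$.
\end{proof}

Main Theorem \ref{main2} follows by covering the sphere with caps and integrating over a family of parallel two-planes.

\section{Appendix}

\subsection{Proof of Lemma \ref{calc}}
Part (i) follows from $\int\langle Y\rangle^k|\partial^\gamma\check a|\,dY\lesssim\delta^{-C}$ and the identity $g\exp(Y)g^{-1}=\exp\Ad_gY$.

For (ii), put $Y*_hZ=h^{-1}\log(e^{hY}e^{hZ})$. This is a polynomial in $(h,Y,Z)$, equal to $Y+Z$ at $h=0$. Its translations preserve Lebesgue measure. The product $\Op(a)\Op(b)$ has kernel
$$\int\check a(Y)\,\check b((-Y)*_hZ)\,dY\qquad\text{at }h=1/N .$$
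Expand in $h$ to order $k$. The remainder is $O(\delta^{-C}N^{-k})$ in $L^1(dZ)$. The leading term has symbol $ab$. The other terms have symbols which are sums of constant multiples of $N^{-j}\partial^{\gamma}a\;\partial^{\gamma'}(\xi^{\gamma''}b)$, with $j\ge1$ and $\gamma\ne0$. They vanish if $a$ is constant near $\operatorname{supp}b$. The argument for the other factor is symmetric.

The first order formula uses no derivative of $\check a$. It therefore remains valid when one kernel is a measure whose moments are $O(\delta^{-C})$, such as the kernel of $m_0(\mathsf P/L)$ in Section \ref{sob}.

For (iii), differentiate $\check a((-rNX)*_{1/N}Y)$ at $r=0$, and similarly on the right. The result is $-N\partial_X\check a$ plus a first order differential operator with bounded polynomial coefficients applied to $\check a$.

For (iv), note that $\Op(a)^*=\Op(\bar a)$. Let $\phi$ be a fixed bump function equal to $1$ near all the supports, and put $e=\phi\,(2B-\int|a_\theta|^2d\mu)^{1/2}$. By (ii),
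$$\int\Op(a_\theta)^*\Op(a_\theta)\,d\mu+\Op(e)^*\Op(e)=2B\Op(\phi^2)+O(\delta^{-C}N^{-1}).$$
The right side has norm $O(B)$.

For (v), put $e=a/(i(\xi(Y)+\phi))$. By (iii),
$$N\Op(a)=(d\pi(Y)+iN\phi)\Op(e)-\Op(e'),$$
where $e'$ is supported in $\operatorname{supp}a$. Integration by parts in $w_j$ replaces $a$ by $-(\tau N)^{-1}(\partial_{w_j}e+\tau e')$. Repeat this $k$ times.\qed

\subsection{Proposition \ref{local} Implies Main Theorem \ref{main1}}
By interpolation with $L^\infty$, we may take $2<p<p_0$. Let $\mathcal L\ge0$ be the left invariant sub-Laplacian, and put
$$\Psi_r=r\mathcal Le^{-r\mathcal L},\qquad\Phi_r=(1+2r\mathcal L)e^{-2r\mathcal L}.$$
These operators are right convolutions with the $\sqrt r$-dilates of Schwartz functions, and the kernel of $\Psi_r$ has mean zero \cite{FS}. For every $k\in\mathbb Z$,
$$f=\Phi_{4^k}f+4\int_0^1\Psi_{4^kr}^2f\,\frac{dr}r .$$
The function $\sup_k\sup_{2^k\le t\le2^{k+1}}|\mathcal A\Phi_{4^k}f|$ is dominated by the Hardy--Littlewood maximal function of $f$ on $\G$.

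Lemma \ref{calc}(iii) gives $\|P_N(R(\exp X)-1)\|_{p\to p}\lesssim N|X|$. So $\|P_N\Psi_r\|_{p\to p}\lesssim\min(1,N\sqrt r)$ for $r\le1$. Sum Proposition \ref{local} over $N$, and then apply the dilations of $\G$. We find $c>0$ such that
$$\Big\|\sup_{2^k\le t\le2^{k+1}}|\mathcal A\Psi_{4^kr}f|\Big\|_p\lesssim r^c\|f\|_p\qquad(k\in\mathbb Z,\ r\le1).$$
We also have $\sum_k\|\Psi_{4^kr}f\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$. This follows by interpolation between the spectral theorem for $p=2$ and the trivial bound for $p=\infty$. Replacing the supremum over $k$ by an $\ell^p$ sum, we conclude that
$$\|\mathcal Mf\|_p\lesssim\|f\|_p+\int_0^1r^c\Big(\sum_k\|\Psi_{4^kr}f\|_p^p\Big)^{1/p}\frac{dr}r\lesssim\|f\|_p.\qed$$

\begin{thebibliography}{99}
\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{The circular maximal operator on Heisenberg radial functions}, arXiv:1912.11718.
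\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.
\bibitem{GHW} A. Govindan Sheri, J. Hickman and J. Wright, \emph{Lacunary maximal functions on homogeneous groups}, arXiv:2305.04700.
\bibitem{K} J. Kim, \emph{Spherical averages on nilpotent groups}, arXiv:2610.36828.
\bibitem{MS} D. M\"uller and A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups}, Israel J. Math. 141 (2004), 315--340.
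\bibitem{NaT} E. K. Narayanan and S. Thangavelu, \emph{An optimal theorem for the spherical maximal operator on the Heisenberg group}, Israel J. Math. 144 (2004), 211--219.
\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.
\bibitem{NeT} A. Nevo and S. Thangavelu, \emph{Pointwise ergodic theorems for radial averages on the Heisenberg group}, Adv. Math. 127 (1997), 307--334.
\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.
\bibitem{R} J. Ryu, \emph{Perturbed Nevo--Thangavelu maximal functions on two-step nilpotent groups}, arXiv:2611.28400.
\bibitem{RS} J. Ryu and A. Seeger, \emph{Spherical maximal functions on two step nilpotent Lie groups}, arXiv:2309.07725.
\bibitem{St} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.
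\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.
\bibitem{H} \emph{The circular maximal operator on the first Heisenberg group}, arXiv:2612.20391.
\end{thebibliography}
\end{document}
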